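\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Quasiperiodic elliptic homogenization with measurable coefficients: rates of optimal order for almost every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
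\maketitle

\begin{abstract}
We study elliptic equations with quasiperiodic coefficients $A(Y+\lambda x)$, where $A$ is only bounded and measurable on $\T^N$. Let $\Lambda$ be the ellipticity constant. For every such $A$, and almost every frequency matrix $\lambda$ and phase $Y$, the correctors and flux correctors grow at most like $R^{1-\sigma}$ for all $\sigma<1/(6\Lambda)$. This gives an algebraic convergence rate and a large-scale Lipschitz estimate whose minimal radius has a polynomial tail. The same holds for almost every choice of scales in multiscale homogenization, and for almost every twist angle of a planar bilayer. The averaged estimates are uniform in $A$, in $N$ and in the scales. We also show that the order $1/\Lambda$ is optimal in every dimension $d\ge2$: for a Baire-typical two-phase medium and almost every $\lambda$, the correctors exceed $R^{1-C_d/\Lambda}$ in mean square along a sequence of radii. The upper bound comes from fractional Sobolev regularity of the cell problem in the variable $\lambda$. The lower bound comes from a hierarchical composite that performs a binary search on $\lambda$.
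\end{abstract}

\noindent{\bf Keywords.} quasiperiodic homogenization, measurable coefficients, correctors, large-scale Lipschitz estimate, small divisors

\noindent{\bf MSC2020.} 35B27, 74Q05, 35B65.

\tableofcontents

\section{Introduction}

\subsection{Motivations}

Let $d\ge2$, $N\ge1$ and $\T^N=\R^N/\Z^N$. We consider the operators
\begin{equation}\label{eq:op}
\mathcal L_{\lambda,Y}=-\diver\big(A(Y+\lambda x)\nabla\big)\qquad\text{in }\R^d,
\end{equation}
where $A:\T^N\to\R^{d\times d}$ is uniformly elliptic, $\lambda\in\R^{N\times d}$ is the frequency matrix and $Y\in\T^N$ is the phase. This class contains the multiscale coefficients $A(x/\eps_1,\dots,x/\eps_k)$ and the twisted bilayers. It also contains the two-phase quasicrystals obtained by cut and projection,
\begin{equation}\label{eq:window}
A_W=\big(\Lambda\one_W+\Lambda^{-1}\one_{\T^N\setminus W}\big)I,\qquad W\subset\T^N.
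\end{equation}

In periodic homogenization, convergence rates and large-scale regularity need no smoothness of the coefficients \cite{AL87,JKO94}. In the quasiperiodic theory, smoothness is the tool that controls the small divisors $|\lambda^Tn|$, $n\in\Z^N$. Kozlov \cite{Koz78} obtained bounded correctors for Diophantine $\lambda$ and sufficiently smooth $A$. Shen \cite{S15}, Armstrong-Gloria-Kuusi \cite{AGK16} and Shen-Zhuge \cite{SZ18} obtained rates in terms of moduli of almost periodicity. The last of these works allows discontinuous coefficients. For \eqref{eq:op}, however, algebraic decay of the moduli is derived from a modulus of continuity of $A$.

The sharpest result of this kind is due to Niu-Wang-Xu-Zhuge \cite{NWXZ26}. Settling a conjecture from \cite{NZ23}, they proved a Lipschitz estimate that is uniform in $\lambda$ for H\"older continuous $A$. They also proved that if $A\in C^{\alpha}$ and $|\lambda^Tn|\ge c|n|^{-\beta}$ with $\beta>\alpha$, then the correctors grow at most like $R^{1-\alpha/\beta}$, and they gave examples attaining this rate. The gain $\alpha/\beta$ vanishes with the regularity of $A$. Some restriction on $\lambda$ is unavoidable, since convergence can be arbitrarily slow for a dense set of frequencies \cite{GG91}.

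This leaves a basic question. Does a quantitative theory exist when $A$ is merely measurable, and if so, what is the rate for a typical frequency? We show that the rate is always algebraic for almost every $\lambda$. The exponent is governed by the ellipticity alone, and its optimal order is $1/\Lambda$.

\subsection{Assumptions and main results}

Our only assumption is that $A$ is measurable and that, for some $\Lambda>1$,
\begin{equation}\label{eq:ell}
|\zeta|^2+|A(Y)\zeta|^2\le(\Lambda+\Lambda^{-1})\,\zeta\cdot A(Y)\zeta\qquad\text{for }Y\in\T^N,\ \zeta\in\R^d.
\end{equation}
For symmetric $A$ this is the condition $\Lambda^{-1}I\le A\le\Lambda I$. In general it implies $\zeta\cdot A\zeta\ge\Lambda^{-1}|\zeta|^2$ and $|A\zeta|\le\Lambda|\zeta|$. Conversely, these two inequalities imply \eqref{eq:ell} with $2\Lambda^3$ in place of $\Lambda$. Throughout the paper,
\begin{equation*}
s:=\frac1{6\Lambda}.
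\end{equation*}

We call $\lambda$ \emph{nonresonant} if $\lambda^Tn\ne0$ for all $n\in\Z^N\setminus\{0\}$. In this case there is a homogenized matrix $\overline A_\lambda$. For almost every $Y$ there are also correctors $\chi=(\chi_j)$ and flux correctors $\phi=(\phi_{klj})$ with
\begin{equation}\label{eq:corr}
\sum_k\partial_k\phi_{klj}=\big[A(Y+\lambda x)(e_j+\nabla\chi_j)-\overline A_\lambda e_j\big]_l,\qquad\phi_{klj}=-\phi_{lkj};
\end{equation}
see Section \ref{sec:cell}. With $B_R=B(0,R)$, we measure their growth by
\begin{equation*}
\Theta(R):=\frac1R\bigg(\fint_{B_R}\Big|(\chi,\phi)-\fint_{B_R}(\chi,\phi)\Big|^2\bigg)^{1/2},
\end{equation*}
and we write $\Theta_\chi(R)$ for the same quantity with $\chi$ alone.

A probability measure $\PP$ on $\R^{N\times d}$ is called \emph{admissible} in either of the following cases.
\begin{itemize}
\item[(G)] $\PP$ is Gaussian, possibly degenerate, with arbitrary mean $\lambda_*$, and
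$\int|(\lambda-\lambda_*)^Tn|^2\dd\PP\ge1$ for all $n\in\Z^N\setminus\{0\}$.
\item[(T)] $d=2$, $N=4$, and $\PP$ is the law of $\lambda=\binom{I}{R_\theta}$, where $R_\theta$ is the rotation by a uniformly distributed angle $\theta$.
\end{itemize}
In both cases $\PP$-almost every $\lambda$ is nonresonant. Taking independent entries of variance one in (G) covers Lebesgue-almost every $\lambda\in\R^{N\times d}$. Taking $\lambda=(\eps_1^{-1}I,\dots,\eps_k^{-1}I)^T$, with independent Gaussian $\eps_i^{-1}$ of variance one and arbitrary means, covers almost every choice of scales. No separation of scales is involved. We write $\langle\cdot\rangle$ for the integral in $(\lambda,Y)$ with respect to $\PP\otimes\mathrm dY$.

\begin{theorem}[Algebraic sublinear growth]\label{thm:growth}
Let $A$ satisfy \eqref{eq:ell} and let $\PP$ be admissible. Then
\begin{equation}\label{eq:growth}
\big\langle\Theta(R)^2\big\rangle\le C\Lambda^2R^{-2s}\qquad\text{for every }R>0,
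\end{equation}
where $C$ depends only on $d$. Moreover, $\langle\sup_{R\ge1}R^{2\sigma}\Theta(R)^2\rangle<\infty$ for every $\sigma<s$. In particular, $\Theta(R)=O(R^{-\sigma})$ for almost every $(\lambda,Y)$.
\end{theorem}

The same estimate holds for systems and for nonlinear strongly monotone equations; see Remark \ref{rem:nonlinear}.

\begin{theorem}[Lipschitz estimate and convergence rate]\label{thm:lip}
Let $A$ satisfy \eqref{eq:ell} and let $\PP$ be admissible.
\begin{itemize}
\item[(i)] There is a radius $r_*(\lambda,Y)\ge1$, with $\langle\one_{\{r_*>R\}}\rangle\le CR^{-2s}$ for $R\ge1$, such that every weak solution of $\mathcal L_{\lambda,Y}u=0$ in $B_R$ satisfies
\begin{equation*}
\fint_{B_r}|\nabla u|^2\le C\fint_{B_R}|\nabla u|^2\qquad\text{for }r_*\le r\le R.
\end{equation*}
\item[(ii)] Let $\cO$ be a bounded $C^{1,1}$ domain, $f\in L^2(\cO)$ and $0<\eps\le1$. Let $u_\eps,u\in H^1_0(\cO)$ solve
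$-\diver(A(Y+\lambda x/\eps)\nabla u_\eps)=f=-\diver(\overline A_\lambda\nabla u)$. Then
\begin{equation*}
\big\langle\|u_\eps-u\|_{L^2(\cO)}^2\big\rangle^{1/2}\le C\eps^{s/2}\|f\|_{L^2(\cO)}.
\end{equation*}
\end{itemize}
The constant $C$ depends only on $d$ and $\Lambda$, and in (ii) also on $\cO$.
\end{theorem}

The dependence of $s$ on $\Lambda$ is not an artifact of the proof. Let $\mathcal W$ be the complete metric space of measurable sets $W\subset\T^N$, modulo null sets, with distance $|W\triangle W'|$.

\begin{theorem}[Optimality]\label{thm:opt}
For each $d\ge2$ there are $C_d$ and $\Lambda_0(d)$ with the following property. Let $N>d$ and $\Lambda\ge\Lambda_0$. Let $\PP$ be any Borel probability measure carried by the nonresonant matrices of rank $d$. Then for every $W$ in a dense $G_\delta$ subset of $\mathcal W$, the correctors of the coefficient \eqref{eq:window} satisfy
\begin{equation*}
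\limsup_{R\to\infty}R^{C_d/\Lambda}\,\|\Theta_\chi(R)\|_{L^2(\T^N)}=\infty\qquad\text{for $\PP$-almost every }\lambda.
\end{equation*}
\end{theorem}

Let $\sigma_*$ be the supremum of all $\sigma$ with $\|\Theta_\chi(R)\|_{L^2(\T^N)}=O(R^{-\sigma})$. For large $\Lambda$ and a typical window $W$, Theorems \ref{thm:growth} and \ref{thm:opt} together give
\begin{equation*}
\frac1{6\Lambda}\le\sigma_*\le\frac{C_d}\Lambda
\end{equation*}
for almost every frequency matrix with $N>d$. The same bounds hold for almost every choice of $k\ge2$ scales, and for almost every twist angle. Since the contrast of $A_W$ is $\Lambda^2$, the generic exponent has the order of the inverse square root of the contrast.

\paragraph{Comparison with earlier work.}
To our knowledge, Theorem \ref{thm:growth} is the first algebraic rate for \eqref{eq:op} that needs no modulus of continuity of $A$ in any norm. The null set of frequencies depends on $A$ and is not described by a Diophantine condition. The theorem gives new information even for $A\in C^\alpha$. For almost every $\lambda$, the Diophantine exponent $\beta$ can be any number above $N/d-1$, so the gain $\alpha/\beta$ in \cite{NWXZ26} tends to zero as $\alpha\to0$ or $N\to\infty$. The gain $s$ does not. The constants in the Lipschitz estimate of \cite{NWXZ26} depend on $N$ and on the H\"older norm, while those in Theorem \ref{thm:lip} depend on neither.

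In exchange, our estimates hold in $L^2$ averages, above the scale $r_*$, and for almost every phase. A measurable $A$ has no trace on a prescribed leaf, so some restriction on the phase is natural. We determine the order of the generic exponent, not its exact value. Optimality is proved for the growth of the correctors, and we do not claim it for the exponent in Theorem \ref{thm:lip}(ii).

\subsection{Proof outline}

\paragraph{Why averaging in $\lambda$ is not enough.}
The correctors are controlled by the Fourier coefficients $\widehat P_\lambda(n)$ of a field $P_\lambda$ on $\T^N$, at the modes where $|\lambda^Tn|$ is small. Each fixed mode is nearly resonant only for a small set of $\lambda$. If $P_\lambda$ did not depend on $\lambda$, Fubini's theorem would give a rate independent of $\Lambda$. But $P_\lambda$ does depend on $\lambda$, and it may put its mass on whichever mode is resonant. Theorem \ref{thm:opt} shows that this really happens.

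\paragraph{Regularity in the frequency.}
We use the form of the cell problem due to Eyre and Milton \cite{EM99}. It is a fixed point equation for the composition of two maps. One is a pointwise contraction, with constant at most $e^{-2/\Lambda}$, which does not involve $\lambda$. The other is a reflection which does not involve $A$. When $\lambda$ moves along an ellipse, the symbol of the reflection has bounded variation, uniformly in $n$. It therefore acts on $\dot H^s$ in the parameter with norm $1+O(s)$, and the contraction survives for $s\simeq1/\Lambda$. A function in $\dot H^s$ cannot concentrate on a short interval, which gives the rate.

Playing a contraction against an interpolated norm is the mechanism behind higher integrability of gradients \cite{Mey63}. Here it is applied in the frequency variable. Averaging over a transversal parameter is familiar from projection theorems \cite{Kau68,PS00}. We pass from ellipses to Gaussian measures by the rotation argument of Maurey and Pisier \cite{Pis86}.

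\paragraph{A composite that searches for the resonance.}
The normal of the laminate defined by $m\in\Z^N$ is $\lambda^Tm$. An insulated wire containing such a laminate is therefore a switch, which conducts or not according to the value of $\lambda$. Each switch has a resistance or a leakage of order $1/\Lambda$. A tree of switches can thus read about $\Lambda$ binary digits of $\lambda$ while losing only a fixed fraction of the signal. At the leaf reached by the current we modulate the medium with a mode that Dirichlet's theorem makes nearly resonant. The general tools here, hierarchical composites and trial fields, are classical \cite{Mil02}.

\paragraph{Organization of the paper.}
Section \ref{sec:cell} sets up the cell problem. Section \ref{sec:freq} proves the regularity in the frequency. Section \ref{sec:proofs} proves Theorems \ref{thm:growth} and \ref{thm:lip}, and Section \ref{sec:opt} proves Theorem \ref{thm:opt}. We write $\|\cdot\|$ for the norm of $L^2(\T^N)$. Integrals without a domain are over $\T^N$.

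\section{The lifted cell problem}\label{sec:cell}

In this section and the next we allow a nonlinear flux. Let $a(Y,\zeta)\in\R^d$ be measurable in $Y$, with $a(Y,0)=0$ and
\begin{equation}\label{eq:mono}
|\zeta-\zeta'|^2+|a(Y,\zeta)-a(Y,\zeta')|^2\le(\Lambda+\Lambda^{-1})(\zeta-\zeta')\cdot\big(a(Y,\zeta)-a(Y,\zeta')\big).
\end{equation}
For $a(Y,\zeta)=A(Y)\zeta$ this is \eqref{eq:ell}. The map $\zeta\mapsto\zeta+a(Y,\zeta)$ is Lipschitz and strongly monotone, hence bijective. So we may define $\cH$ by
\begin{equation*}
\cH\big(Y,\zeta+a(Y,\zeta)\big)=\zeta-a(Y,\zeta).
\end{equation*}
Then $\cH(Y,0)=0$. Expanding the squares shows that \eqref{eq:mono} is equivalent to $\cH(Y,\cdot)$ being Lipschitz with constant
\begin{equation}\label{eq:kappa}
\kappa:=\frac{\Lambda-1}{\Lambda+1}\le e^{-2/\Lambda}.
\end{equation}

Put $\Gamma(\xi)=\xi\otimes\xi/|\xi|^2$ for $\xi\ne0$, and $\Gamma(0)=0$. Let $\Gamma_\lambda$ be the Fourier multiplier on $L^2(\T^N;\R^d)$ with symbol $\Gamma(\lambda^Tn)$. It is the orthogonal projection onto the closure of the gradients $\lambda^T\nabla_Yw$. Thus $U_\lambda:=2\Gamma_\lambda-I$ is an isometric involution. The cell problem with slope $p\in\R^d$ is
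\begin{equation}\label{eq:cell}
G-p\in\Ran\Gamma_\lambda,\qquad\Gamma_\lambda Q=0,\qquad Q=a(\cdot,G).
\end{equation}

\begin{lemma}\label{lem:cell}
For every $\lambda$ and $p$, problem \eqref{eq:cell} has a unique solution, and
\begin{equation}\label{eq:energy}
\|G\|^2+\|Q\|^2\le(\Lambda+\Lambda^{-1})\,p\cdot\int Q\le4\Lambda^2|p|^2.
\end{equation}
The field $P_\lambda:=G+Q$ is the unique solution in $L^2(\T^N;\R^d)$ of
\begin{equation}\label{eq:fixed}
P=2p+U_\lambda\cH(\cdot,P).
\end{equation}
\end{lemma}

\begin{proof}
The relation $Q=a(\cdot,G)$ means $G-Q=\cH(\cdot,P)$, where $P=G+Q$. Since $\Gamma_\lambda p=0$, the first two conditions in \eqref{eq:cell} hold if and only if $\Gamma_\lambda P=G-p$. This can be written as $U_\lambda P=G-Q-2p$. Applying $U_\lambda$ and using $U_\lambda p=-p$, we see that \eqref{eq:cell} is equivalent to \eqref{eq:fixed}. The right side of \eqref{eq:fixed} is a contraction. Finally, $\int G\cdot Q=p\cdot\int Q$, so \eqref{eq:energy} follows from \eqref{eq:mono} with $\zeta'=0$ and the Cauchy-Schwarz inequality.
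\end{proof}

The Picard iteration shows that $P_\lambda$ is a Borel function of $\lambda$. In the linear case we set $\overline A_\lambda p=\int Q$. By \eqref{eq:energy} and Jensen's inequality, $\overline A_\lambda$ satisfies \eqref{eq:ell}.

Now let $\lambda$ be nonresonant and write $\xi=\lambda^Tn$. For $n\ne0$, the vector $\widehat G(n)$ is parallel to $\xi$ and $\widehat Q(n)$ is orthogonal to $\xi$. Define
\begin{align*}
\chi(x)&=\sum_{n\ne0}\frac{\xi\cdot\widehat G(n)}{2\pi i|\xi|^2}\,e^{2\pi in\cdot Y}\big(e^{2\pi i\xi\cdot x}-1\big),\\
\phi_{kl}(x)&=\sum_{n\ne0}\frac{\xi_k\widehat Q_l(n)-\xi_l\widehat Q_k(n)}{2\pi i|\xi|^2}\,e^{2\pi in\cdot Y}\big(e^{2\pi i\xi\cdot x}-1\big).
\end{align*}
By Parseval's identity in $Y$, both series converge in $L^2(\T^N;H^1(B_R))$ for every $R$. For almost every $Y$,
\begin{equation*}
p+\nabla\chi(x)=G(Y+\lambda x),\qquad\sum_k\partial_k\phi_{kl}(x)=Q_l(Y+\lambda x)-\int Q_l.
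\end{equation*}
In the linear case, the slopes $p=e_j$ give the fields in \eqref{eq:corr}. Set
\begin{equation*}
\cE_\lambda(R;p)^2:=\sum_{n\ne0}\min\{1,(R|\lambda^Tn|)^{-2}\}\,|\widehat P_\lambda(n)|^2,
\end{equation*}
and define $\cD_\lambda(R;p)$ in the same way with $\widehat G$ in place of $\widehat P_\lambda$. In the linear case, $\cE_\lambda(R)^2$ and $\cD_\lambda(R)^2$ denote the sums of these squares over $p=e_1,\dots,e_d$.

\begin{lemma}\label{lem:parseval}
With constants depending only on $d$,
\begin{equation*}
\|\Theta(R)\|\simeq\cE_\lambda(R),\qquad\|\Theta_\chi(R)\|\simeq\cD_\lambda(R),\qquad\sup_{|x|\le R}\|(\chi,\phi)(x)\|\le CR\,\cE_\lambda(R).
\end{equation*}
The same holds for each single slope $p$, also for nonlinear $a$.
\end{lemma}

\begin{proof}
We have $|\widehat P_\lambda(n)|^2=|\widehat G(n)|^2+|\widehat Q(n)|^2$ for $n\ne0$. The mean square oscillation of $e^{2\pi i\xi\cdot x}$ on $B_R$ is comparable to $\min\{1,R^2|\xi|^2\}$. This last quantity also bounds $|e^{2\pi i\xi\cdot x}-1|^2$ for $|x|\le R$, up to a constant. The lemma now follows from Parseval's identity in $Y$.
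\end{proof}

\section{Regularity with respect to the frequency}\label{sec:freq}

For a function $f$ on $\R$ with values in a Hilbert space, and $0<t<1$, let
\begin{equation}\label{eq:seminorm}
[f]_t^2:=\int_\R|\tau|^{2t}|\mathcal Ff(\tau)|^2\dd\tau=c_t\int_\R\int_\R\frac{|f(\theta)-f(\theta')|^2}{|\theta-\theta'|^{1+2t}}\dd\theta\dd\theta',
\end{equation}
where $\mathcal F$ is the unitary Fourier transform with kernel $e^{-2\pi i\tau\theta}$. We use the first expression for the reflection and the second for the contraction. It is important that they are equal, and not just comparable.

\begin{lemma}\label{lem:mult}
Let $\xi(\theta)=\xi_*+\xi_0\cos\theta+\xi_1\sin\theta$ with $\xi_*,\xi_0,\xi_1\in\R^d$, and let $U(\theta)=2\Gamma(\xi(\theta))-I$. If $0<t\le1/4$ and $f\in H^t(\R;\mathbb C^d)$ is supported in $[0,2\pi]$, then
\begin{equation*}
[Uf]_t\le17^{4t}[f]_t.
\end{equation*}
\end{lemma}

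\begin{proof}
If $\xi\equiv0$, then $U=-I$. Otherwise $\xi$ has finitely many zeros in $[0,2\pi]$, and $U$ extends analytically across them. For almost every unit vector $v$, the function $v\cdot\xi(\theta)$ has at most two zeros in a period. By Crofton's formula, the spherical curve $\xi/|\xi|$ has length at most $2\pi$. Hence $\int_0^{2\pi}|U'|\dd\theta\le4\pi$, where $|U'|$ is the operator norm. Redefine $U$ to be constant on $(-\infty,0]$ and on $[2\pi,\infty)$, keeping it continuous. Then
\begin{equation*}
U(\theta)=\frac{U(0)+U(2\pi)}2+\frac12\int_0^{2\pi}\sgn(\theta-\theta')\,U'(\theta')\dd\theta'.
\end{equation*}
On the Fourier side, multiplication by $\sgn(\cdot-\theta')$ is the Hilbert transform, up to unimodular factors. The norm of the Hilbert transform on $L^2(|\tau|^{1/2}\mathrm d\tau)$ is $\tan(3\pi/8)=1+\sqrt2$. Indeed, on even and odd functions the Mellin transform turns it into multiplication by $\tan(\pi z/2)$ and $-\cot(\pi z/2)$ on the line $\operatorname{Re}z=3/4$.

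It follows that $\mathcal FU\mathcal F^{-1}$ has norm at most $1+2\pi(1+\sqrt2)<17$ on $L^2(|\tau|^{1/2}\mathrm d\tau)$. It is an isometry of $L^2(\mathrm d\tau)$. Interpolation with change of measure \cite{SW58} gives the bound $17^{4t}$ on $L^2(|\tau|^{2t}\mathrm d\tau)$.
\end{proof}

The next proposition is the key estimate. Its constants are absolute.

\begin{proposition}\label{prop:ellipse}
Let $a$ satisfy \eqref{eq:mono}, and let $\lambda(\theta)=\lambda_*+\lambda_0\cos\theta+\lambda_1\sin\theta$ with arbitrary $\lambda_*,\lambda_0,\lambda_1\in\R^{N\times d}$. Put $P(\theta)=P_{\lambda(\theta)}$ for $\theta\in[0,2\pi]$ and $P(\theta)=0$ otherwise. Then, as a function with values in $L^2(\T^N;\R^d)$,
\begin{equation}\label{eq:Hs}
[P]_s\le C\Lambda|p|.
\end{equation}
Moreover, for $\mu>0$ let
\begin{equation*}
F_n=\big\{\theta\in[0,2\pi]:\ |\lambda(\theta)^Tn|\le\mu,\ |\lambda'(\theta)^Tn|\ge\tfrac12\big\}.
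\end{equation*}
Then
\begin{equation}\label{eq:resonant}
\sum_{n\in\Z^N}\int_{F_n}|\widehat P_{\lambda(\theta)}(n)|^2\dd\theta\le C\Lambda^2\mu^{2s}|p|^2.
\end{equation}
\end{proposition}

\begin{proof}
Define $P^0=0$ and
\begin{equation*}
P^{j+1}(\theta)=2p\,\one_{[0,2\pi]}(\theta)+U_{\lambda(\theta)}\cH\big(\cdot,P^j(\theta)\big).
\end{equation*}
These functions vanish outside $[0,2\pi]$, and $P^j(\theta)\to P(\theta)$ in $L^2(\T^N)$ for every $\theta$.

The map $\cH$ does not depend on $\theta$. So the second expression in \eqref{eq:seminorm} gives $[\cH(\cdot,f)]_s\le\kappa[f]_s$. By Parseval's identity in $Y$, $[f]_s^2=\sum_n[\widehat f(n)]_s^2$. The operator $U_{\lambda(\theta)}$ acts on each mode separately, so Lemma \ref{lem:mult} gives $[U_{\lambda(\cdot)}f]_s\le17^{4s}[f]_s$. By \eqref{eq:kappa} and the choice of $s$,
\begin{equation*}
\kappa\,17^{4s}\le\exp\Big(-\frac{2-\frac23\log17}{\Lambda}\Big)\le e^{-1/(10\Lambda)}.
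\end{equation*}
Since $s\le1/6$, we also have $[\one_{[0,2\pi]}]_s\le C$. Hence
\begin{equation*}
[P^{j+1}]_s\le C|p|+e^{-1/(10\Lambda)}[P^j]_s,
\end{equation*}
and so $[P^j]_s\le C\Lambda|p|$ for all $j$. Fatou's lemma yields \eqref{eq:Hs}.

For a set $F\subset\R$ of finite positive measure and $f\in H^s(\R)$, we have
\begin{equation}\label{eq:sobolev}
\int_F|f|^2\le8|F|^{2s}[f]_s^2.
\end{equation}
To see this, split $f$ at the frequency $|\tau|=1/|F|$. The square of the $L^2$ norm of the high part is at most $|F|^{2s}[f]_s^2$. By the Cauchy-Schwarz inequality, the square of the supremum of the low part is at most $3|F|^{2s-1}[f]_s^2$.

The curve $\theta\mapsto\lambda(\theta)^Tn$ is a possibly degenerate ellipse. By convexity, its part inside a ball of radius $\mu$ has length at most $2\pi\mu$, counted with multiplicity. Its speed on $F_n$ is at least $1/2$, so $|F_n|\le4\pi\mu$. We apply \eqref{eq:sobolev} to each $\widehat P(n)$, sum over $n$, and use \eqref{eq:Hs} to get \eqref{eq:resonant}.
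\end{proof}

\begin{proposition}\label{prop:average}
Let $a$ satisfy \eqref{eq:mono} and let $\PP$ be admissible. Then, with an absolute constant $C$,
\begin{equation*}
\int\cE_\lambda(R;p)^2\dd\PP(\lambda)\le C\Lambda^2R^{-2s}|p|^2\qquad\text{for every }R>0.
\end{equation*}
\end{proposition}

\begin{proof}
We claim that for all $\mu>0$,
\begin{equation}\label{eq:lowmass}
\int\sum_{n\ne0}\one_{\{|\lambda^Tn|\le\mu\}}|\widehat P_\lambda(n)|^2\dd\PP(\lambda)\le C\Lambda^2\mu^{2s}|p|^2.
\end{equation}
For $\mu\ge1$ this follows from \eqref{eq:energy}, so let $\mu<1$.

In case (T), $\lambda(\theta)$ is itself an ellipse. Write $n=(n_1,n_2)\in\Z^2\times\Z^2$. If $n\ne0$ and $|\lambda(\theta)^Tn|\le\mu$, then $n_2\ne0$, and so $|\lambda'(\theta)^Tn|=|n_2|\ge1$. Thus \eqref{eq:lowmass} follows from \eqref{eq:resonant}.

In case (G), let $\lambda_0,\lambda_1$ be independent copies of $\lambda-\lambda_*$, and form $\lambda(\theta)$ as in Proposition \ref{prop:ellipse}. For each $\theta$, the pair $(\lambda(\theta),\lambda'(\theta))$ has the law of $(\lambda_*+\lambda_0,\lambda_1)$. In particular, $\lambda'(\theta)$ is independent of $\lambda(\theta)$. For $n\ne0$, the variable $X=|\lambda_1^Tn|^2$ satisfies $\mathbb EX\ge1$ and $\mathbb EX^2\le3(\mathbb EX)^2$. By the Paley-Zygmund inequality, $X\ge1/4$ with probability at least $3/16$. So the expectation of the left side of \eqref{eq:resonant} is at least $2\pi\cdot\frac3{16}$ times the left side of \eqref{eq:lowmass}. This proves the claim.

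Finally,
\begin{equation*}
\min\{1,(R|\xi|)^{-2}\}=\int_{1/R}^\infty\one_{\{|\xi|\le\mu\}}\frac{2\dd\mu}{R^2\mu^3},
\end{equation*}
and the proposition follows by integrating \eqref{eq:lowmass} in $\mu$.
\end{proof}

\begin{remark}\label{rem:nonlinear}
By Proposition \ref{prop:average} and Lemma \ref{lem:parseval}, the nonlinear corrector and flux corrector of slope $p$ satisfy \eqref{eq:growth} with an extra factor $|p|^2$. For systems, $G$ and $Q$ are matrices and $\Gamma_\lambda$ acts on each row. Nothing else changes in Sections \ref{sec:cell} and \ref{sec:freq}.
\end{remark}

\section{Sublinear growth, Lipschitz estimate and convergence rate}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Estimate \eqref{eq:growth} follows from Lemma \ref{lem:parseval} and Proposition \ref{prop:average}. Note that
\begin{equation}\label{eq:doubling}
\Theta(R)\le2^{1+d/2}\,\Theta(R')\qquad\text{for }R\le R'\le2R.
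\end{equation}
Hence $\sup_{R\ge1}R^{2\sigma}\Theta(R)^2\le C\sum_{j\ge0}2^{2\sigma j}\Theta(2^j)^2$ for $0\le\sigma<s$. The right side is integrable by \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
(i) For nonresonant $\lambda$, the field $A(Y+\lambda\,\cdot)$ is stationary and ergodic under $\mathrm dY$. We use the following result of Gloria-Neukamm-Otto \cite[Theorem 1]{GNO20}. There are $c_0,C>0$, depending only on $d$ and $\Lambda$, such that the inequality in (i) holds whenever $r\le R$ and
\begin{equation*}
r\ge\inf\{\rho>0:\ \Theta(\rho')\le c_0\text{ for all }\rho'\ge\rho\}.
\end{equation*}
Let $r_*$ be the larger of $1$ and this infimum. If $r_*>R\ge1$, then by \eqref{eq:doubling} we have $\Theta(2^jR)\ge2^{-1-d/2}c_0$ for some $j\ge0$. Chebyshev's inequality and \eqref{eq:growth} give
\begin{equation*}
\langle\one_{\{r_*>R\}}\rangle\le C\sum_{j\ge0}(2^jR)^{-2s}\le CR^{-2s}.
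\end{equation*}

(ii) Fix a nonresonant $\lambda$ and assume $\|f\|_{L^2(\cO)}=1$. Then $\|u\|_{H^2(\cO)}\le C$, and $u$ does not depend on $Y$. For $0<\delta\le1$, let $\eta$ be a cutoff with $|\nabla\eta|\le C/\delta$, equal to $0$ within distance $\delta$ of $\partial\cO$ and to $1$ beyond distance $2\delta$. The field $h=\eta\nabla u$ satisfies
\begin{equation*}
\|\nabla u-h\|_{L^2(\cO)}^2\le C\delta,\qquad\|\nabla h\|_{L^2(\cO)}^2\le C\delta^{-1}.
\end{equation*}
Write $A^\eps=A(Y+\lambda x/\eps)$ and $(\chi^\eps,\phi^\eps)=\eps(\chi,\phi)(x/\eps)$. By Lemma \ref{lem:parseval},
\begin{equation}\label{eq:pointwise}
\int|(\chi^\eps,\phi^\eps)(x)|^2\dd Y\le C\cE_\lambda(1/\eps)^2\qquad\text{for }x\in\cO.
\end{equation}
Let $w=u_\eps-u-\chi^\eps_jh_j$, with summation over repeated indices. By Fubini's theorem, $w\in H^1_0(\cO)$ for almost every $Y$. Using \eqref{eq:corr} and the skew-symmetry of $\phi$, we find
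\begin{equation*}
\diver(A^\eps\nabla w)=\diver\big\{(\overline A_\lambda-A^\eps)(\nabla u-h)-\chi_j^\eps A^\eps\nabla h_j\big\}+\partial_l\big(\phi^\eps_{klj}\partial_kh_j\big).
\end{equation*}
The energy estimate, Poincar\'e's inequality and \eqref{eq:pointwise} give
\begin{equation*}
\int\|u_\eps-u\|^2_{L^2(\cO)}\dd Y\le C\big\{\delta+\delta^{-1}\cE_\lambda(1/\eps)^2\big\}.
\end{equation*}
We take $\delta=\eps^s$, integrate in $\lambda$, and apply Proposition \ref{prop:average}.
\end{proof}

\section{Optimality}\label{sec:opt}

In this section all coefficients are symmetric and positive definite, and $\lambda$ is always nonresonant. We write $\overline B$ for the homogenized matrix of a coefficient $B$, and $\cD_\lambda(R;B)$ for the quantity $\cD_\lambda(R)$ of $B$. We use the two classical variational principles
\begin{equation}\label{eq:var}
\begin{aligned}
p\cdot\overline Bp&=\min\Big\{\int G\cdot BG:\ G-p\in\Ran\Gamma_\lambda\Big\},\\
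p\cdot\overline B^{-1}p&=\min\Big\{\int Q\cdot B^{-1}Q:\ \Gamma_\lambda Q=0,\ \int Q=p\Big\}.
\end{aligned}
\end{equation}
They show that $B\mapsto\overline B$ is monotone, concave and positively homogeneous for the order of quadratic forms. They also show that $\overline B$ lies between the harmonic and arithmetic means of $B$.

If $\Lambda^{-1}I\le B\le\Lambda I$ and $G$ solves \eqref{eq:cell} for $B$, then every $V\in L^2(\T^N;\R^d)$ satisfies
\begin{equation}\label{eq:stability}
\|V-G\|\le C_\Lambda\big(\|(I-\Gamma_\lambda)(V-p)\|+\|\Gamma_\lambda BV\|\big).
\end{equation}
Indeed, $(I-\Gamma_\lambda)(V-G)=(I-\Gamma_\lambda)(V-p)$, and the remaining part $\Gamma_\lambda(V-G)$ is estimated by testing $B(V-G)$ against it.

\subsection{Composites and a div-curl estimate}

We define composites and layouts by induction. The \emph{composites of rank $0$} are the conductor $\Lambda I$ and the insulator $\Lambda^{-1}I$. A \emph{layout of rank at most $r$} is a family of coefficients
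\begin{equation*}
B_\lambda(Y)=\sum_i\one_{E_i}(Y)\,S_i(\lambda),
\end{equation*}
where the $S_i$ are composites of rank at most $r$, and $(E_i)$ is a finite measurable partition of $\T^N$ that \emph{does not depend on $\lambda$}. The function $\lambda\mapsto\overline{B_\lambda}$ is then a \emph{composite of rank at most $r+1$}. Composites are Borel functions of $\lambda$, with values between $\Lambda^{-1}I$ and $\Lambda I$. The layouts of rank $0$ are exactly the coefficients $A_W$.

The following lemma is a form of reiterated homogenization.

\begin{lemma}\label{lem:subst}
Let $B$ be a layout of rank at most $r+1$. There are layouts $B^j$ of rank at most $r$, equal to $B$ on those $E_i$ for which $S_i$ has rank $0$, such that
\begin{equation*}
\liminf_{j\to\infty}\cD_\lambda(R;B^j_\lambda)\ge\cD_\lambda(R;B_\lambda)\qquad\text{for all }\lambda\text{ and }R.
\end{equation*}
\end{lemma}

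\begin{proof}
Write $S_i=\overline{C^i}$ with layouts $C^i$ of rank at most $r$, taking $C^i$ constant if $S_i$ has rank $0$. Put $B^j(Y)=\sum_i\one_{E_i}(Y)C^i(jY)$. Fix $\lambda$ and $p$. By Fatou's lemma for series, it suffices to show that the solutions $G^j$ for $B^j$ converge weakly to the solution $G$ for $B$.

Let $f\in L^\infty(\T^N)$, and let $F\in L^2(\T^N;\R^d)$ have mean zero. Then $fF(j\,\cdot)\rightharpoonup0$ and
\begin{equation}\label{eq:twoscale}
\big\|\Gamma_\lambda\big(fF(j\,\cdot)\big)-f\,(\Gamma_\lambda F)(j\,\cdot)\big\|\to0.
\end{equation}
For exponentials, this holds because $\Gamma(\lambda^T(n+jm))\to\Gamma(\lambda^Tm)$ when $m\ne0$. The general case follows by approximating first $F$, and then $f$, by trigonometric polynomials in $L^2$.

Let $V$ be a bounded field, and let $(G^i_k,Q^i_k)$ solve the cell problem for $C^i$ with slope $e_k$. Define
\begin{equation*}
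V^j=V+\sum_{i,k}\one_{E_i}V_k\,(G^i_k-e_k)(j\,\cdot),\quad\text{so that}\quad
B^jV^j=BV+\sum_{i,k}\one_{E_i}V_k\,(Q^i_k-S_ie_k)(j\,\cdot).
\end{equation*}
By \eqref{eq:twoscale}, $(I-\Gamma_\lambda)(V^j-V)\to0$ and $\Gamma_\lambda(B^jV^j-BV)\to0$ strongly. So \eqref{eq:stability} gives $\limsup_j\|V^j-G^j\|\le C\|V-G\|$. Since $V^j\rightharpoonup V$ and $\|V-G\|$ can be made arbitrarily small, $G^j\rightharpoonup G$.
\end{proof}

The next lemma shows that a nearly resonant change of the coefficient forces one of the two correctors to be large.

\begin{lemma}\label{lem:divcurl}
Let $\Lambda^{-1}I\le B,B'\le\Lambda I$, and let $n\ne0$ satisfy $|\lambda^Tn|\le1/R$. Let $G,G'$ be the solutions for $B,B'$ with slope $p=\lambda^Tn/|\lambda^Tn|$. Then, for $\psi(Y)=\cos(2\pi n\cdot Y+\alpha)$ with any $\alpha\in\R$,
\begin{equation*}
\Big|\int\psi\,G\cdot(B'-B)G'\Big|\le C_\Lambda\big\{\cD_\lambda(R;B)+\cD_\lambda(R;B')\big\}.
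\end{equation*}
\end{lemma}

\begin{proof}
By symmetry of the coefficients, $G\cdot(B'-B)G'=G\cdot Q'-G'\cdot Q$. We have
\begin{equation*}
\int G\cdot Q'\,e^{2\pi in\cdot Y}=\sum_m\widehat G(m)\cdot\widehat{Q'}(-n-m).
\end{equation*}
The term $m=0$ vanishes, since $\widehat G(0)=p$ is parallel to $\lambda^Tn$. For $m\ne0$, the vector $\widehat G(m)$ is parallel to $\lambda^Tm$, and $(\lambda^Tm+\lambda^Tn)\cdot\widehat{Q'}(-n-m)=0$. So the $m$-th term is at most
\begin{equation*}
\min\{1,|\lambda^Tn|/|\lambda^Tm|\}\,|\widehat G(m)|\,|\widehat{Q'}(-n-m)|.
\end{equation*}
By the Cauchy-Schwarz inequality, the sum is at most $\cD_\lambda(R;B)\|Q'\|$. The same argument applies to $G'\cdot Q$, and to $-n$ in place of $n$. We conclude by \eqref{eq:energy}.
\end{proof}

\subsection{Switches and trees}\label{sec:trees}

Let $N>d$. A half-open dyadic cube $\Omega\subset\R^{N\times d}$ is called \emph{adapted} if there are $T>0$ and linearly independent $m_0,\dots,m_d\in\Z^N$ with the following property. For $\lambda\in\Omega$, the matrix $M_\lambda$ with rows $T^{-1}\lambda^Tm_1,\dots,T^{-1}\lambda^Tm_d$ satisfies
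\begin{equation*}
\tfrac12I\le M_\lambda M_\lambda^T\le2I.
\end{equation*}
All sufficiently small dyadic cubes containing a given matrix $\lambda$ of rank $d$ are adapted. To see this, choose $v_i$ with $\lambda^Tv_i=e_i$, and let $m_i$ be an integer point nearest to $Tv_i$, with $T$ large.

Fix an adapted cube $\Omega$. Define the bounded function $\omega:\Omega\to\R^d$ by
\begin{equation*}
\lambda^Tm_0=\sum_{i=1}^d\omega_i\,\lambda^Tm_i.
\end{equation*}
In this subsection we work in the physical variables $M_\lambda x$. This replaces $\lambda$ by $\lambda M_\lambda^{-1}$ and each conductivity $S$ by $M_\lambda SM_\lambda^T$, and it commutes with homogenization. In these variables:
\begin{itemize}
\item The conductor is at least $\frac12\Lambda I$ and the insulator is at most $2\Lambda^{-1}I$.
\item We have $\lambda^Tm_i=Te_i$ for $1\le i\le d$. The map $Y\mapsto y=(m_1\cdot Y,\dots,m_d\cdot Y)\in\T^d$ preserves measure. Curl-free and divergence-free fields of $y$ with the correct means are admissible in \eqref{eq:var}.
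\item For every $c\in\mathbb Q^d$, a nonzero integer multiple $m$ of $m_0-\sum_ic_im_i$ lies in $\Z^N$, and $\lambda^Tm$ is parallel to $\omega-c$.
\end{itemize}
Constants in this subsection depend only on $d$.

A \emph{laminate} is the homogenized matrix of a coefficient that depends only on $m\cdot Y$ mod $1$ and equals $S_i$ on an interval of length $\theta_i$. Its normal is $\nu=\lambda^Tm/|\lambda^Tm|$. We may use in \eqref{eq:var} piecewise constant fields $G$ with jumps parallel to $\nu$, and $Q$ with jumps orthogonal to $\nu$. For the laminate $S$ with equal fractions of conductor and insulator, this gives
\begin{equation}\label{eq:lam}
\nu\cdot S\nu\le4/\Lambda,\qquad\zeta\cdot S^{-1}\zeta\le4|\zeta|^2/\Lambda\quad\text{for }\zeta\perp\nu.
\end{equation}
Define the conductance and the resistance in the direction $e_k$ by
\begin{equation*}
g_k(S)=e_k\cdot Se_k,\qquad r_k(S)=e_k\cdot S^{-1}e_k.
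\end{equation*}
The laminate $S$ is a \emph{series} connection for this direction if $m=m_k$, and a \emph{parallel} connection if $m=m_l$ with $1\le l\le d$, $l\ne k$. Trial fields parallel to $e_k$, either constant or supported in one layer, give
\begin{equation}\label{eq:network}
\begin{aligned}
\text{series:}&\quad g_k(S)\le\min_i\theta_i^{-1}g_k(S_i),& r_k(S)&\le\sum_i\theta_ir_k(S_i),\\
\text{parallel:}&\quad g_k(S)\le\sum_i\theta_ig_k(S_i),& r_k(S)&\le\min_i\theta_i^{-1}r_k(S_i).
\end{aligned}
\end{equation}
Below, a cube $q\subset\R^d$ is half-open, with rational center $c_q$ and rational side $\ell_q$.

\begin{lemma}[Switch]\label{lem:switch}
There are constants $C$ and $t$ such that, for each cube $q$ and each $k$, some composite $Z^k_q$ satisfies, for $\lambda\in\Omega$,
\begin{equation*}
r_k(Z^k_q)\le C/\Lambda\ \text{ if }\omega\in q,\qquad g_k(Z^k_q)\le C/\Lambda\ \text{ if }|\omega-c_q|\ge t\ell_q.
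\end{equation*}
\end{lemma}

\begin{proof}
Fix a smooth embedded closed curve $\gamma\subset\T^d$ in the homology class $e_k$. We choose it to contain disjoint straight segments $\gamma_1,\dots,\gamma_d$ of a common length $3h$, with $\gamma_i$ parallel to $e_i$. Choose $\eps_0\le1/(8\sqrt d)$ so small that the $2\eps_0h$-neighborhood of $\gamma$ is tubular. Let $\mathcal T$ be the tube of radius $\eps_0h$ around $\gamma$. Let $\mathcal T_i\subset\mathcal T$ be the cylinder around the middle third of $\gamma_i$.

Fix an integer $t\ge10/\eps_0$ and put $z=(\omega-c_q)/\ell_q$. Fill $\mathcal T_i$ with the laminate in \eqref{eq:lam} whose normal $\nu^i$ is parallel to $z+te_{i+1}$, where $e_{d+1}=e_1$. This laminate is available because $c_q-t\ell_qe_{i+1}$ is rational. Fill the rest of $\mathcal T$ with the conductor and its complement with the insulator. Let $Z^k_q$ be the resulting composite.

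Suppose that $\omega\in q$. Then $|\nu^i\cdot e_i|\le1/t\le\eps_0/10$ for all $i$. Rotate the central part of $\gamma_i$, of length $2h$, about its midpoint through the least angle that makes it orthogonal to $\nu^i$. Reconnect its ends to $\gamma$ by short segments. The new closed curve lies within $\eps_0h/5$ of $\gamma$ and has the same homology class. Mollify the unit current along this curve at scale $\eps_0h/2$. We obtain a divergence-free field $Q$ with mean $e_k$ and $|Q|\le C$. It is supported in $\mathcal T$ and is orthogonal to $\nu^i$ in $\mathcal T_i$. By \eqref{eq:var} and \eqref{eq:lam}, $r_k(Z^k_q)\le C/\Lambda$.

Suppose that $|z|\ge t$. Then $|z_i|\ge|z|/\sqrt d$ for some $i$, and $|z+te_{i+1}|\le2|z|$. Hence $|\nu^i\cdot e_i|\ge1/(2\sqrt d)\ge4\eps_0$. Let $y_0$ be the center of $\mathcal T_i$. The function $\nu^i\cdot(y-y_0)$ is at least $\eps_0h$ on one end of $\mathcal T_i$ and at most $-\eps_0h$ on the other. So there is a $C$-Lipschitz function of $\nu^i\cdot y$ that equals $0$ on the entrance of $\mathcal T_i$ and $1$ on its exit.

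On a lift of $\mathcal T$ to $\R^d$, let $u$ increase in this way at each crossing of $\mathcal T_i$ and be locally constant elsewhere. Then $u-y_k$ descends to a $C$-Lipschitz function on $\mathcal T$. Extend it to a $C$-Lipschitz function $w$ on $\T^d$. The bounded field $G=e_k+\nabla w$ vanishes in $\mathcal T\setminus\mathcal T_i$ and is parallel to $\nu^i$ in $\mathcal T_i$. By \eqref{eq:var} and \eqref{eq:lam}, $g_k(Z^k_q)\le C/\Lambda$.
\end{proof}

\begin{lemma}[Tree]\label{lem:tree}
There are constants $c_1>0$, $K>1$ and $\Lambda_0\ge\max\{16,2/c_1\}$ with the following property. Let $\Lambda\ge\Lambda_0$, $L=\lfloor c_1\Lambda\rfloor$, and let $q$ be a cube. There is a map $\Phi_q$ whose inputs are positive definite matrices $S_v$, indexed by the dyadic subcubes $v$ of $q$ of generation $L$. It is built from the inputs and the two phases by finitely many homogenizations, with partitions independent of $\lambda$. For $\lambda\in\Omega$, if $S_v\le I$ for all $v$, then:
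\begin{itemize}
\item[(i)] $\Phi_q\le I$.
\item[(ii)] If $\omega\in v$, $0\le\eps\le1$, and the input $S_v$ is increased by at least $\eps I$, then $\Phi_q$ increases by at least $\eps K^{-1}I$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $k$ and put $b=2^d$. We define matrices $X^k_v$ for the dyadic subcubes $v$ of $q$, starting with $X_v^k=S_v$ in generation $L$. If $v$ is in an earlier generation, then for each child $v'$ we connect $X^k_{v'}$ and $Z^k_{v'}$ in series, with fractions $1/b$ and $1-1/b$. We then connect these $b$ branches in parallel, with equal fractions, to obtain $X_v^k$. By \eqref{eq:network},
\begin{equation*}
g_k(X^k_v)\le\sum_{v'}\min\{g_k(X^k_{v'}),g_k(Z^k_{v'})\},\qquad
r_k(X^k_v)\le\min_{v'}\big\{r_k(X^k_{v'})+b\,r_k(Z^k_{v'})\big\}.
\end{equation*}

Each generation contains at most $C$ cubes $v'$ with $|\omega-c_{v'}|<t\ell_{v'}$. We iterate the first inequality, using the term $g_k(X^k_{v'})$ for these cubes and $g_k(Z_{v'}^k)\le C/\Lambda$ for the others. If all inputs are at most $I$ and $L\le\Lambda$, we get
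\begin{equation}\label{eq:gbound}
g_k(X^k_q)\le C(1+L/\Lambda)\le C_1.
\end{equation}
Now let $v$ be a cube of generation $L$ containing $\omega$. Iterating the second inequality along the ancestors of $v$ gives, for arbitrary inputs,
\begin{equation}\label{eq:rbound}
r_k(X^k_q)\le r_k(S_v)+C_2L/\Lambda.
\end{equation}

Next we combine the $d$ directions. Let $0<\eta\le1/2$ and identify $\T^d$ with $[0,1)^d$. Consider the bars
\begin{equation*}
\mathcal B_k=\{y:\ y_l<\eta\text{ for all }l\ne k\}.
\end{equation*}
Fill their common cube $[0,\eta)^d$ with the conductor, the rest of $\mathcal B_k$ with $X_q^k$, and the remainder of $\T^d$ with the insulator. Let $\Phi_q$ be the homogenized matrix. The trial fields
\begin{equation*}
G=\frac1{1-\eta}\sum_kp_k\one_{\{y_k\ge\eta\}}e_k,\qquad Q=\eta^{1-d}\sum_kp_k\one_{\mathcal B_k}e_k
\end{equation*}
give
\begin{equation*}
\Phi_q\le\Big(2\eta^{d-1}\max_kg_k(X^k_q)+\frac8\Lambda\Big)I,\qquad
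\Phi_q^{-1}\le\eta^{1-d}\Big(\max_kr_k(X_q^k)+\frac2\Lambda\Big)I.
\end{equation*}
Choose $\eta$ with $2\eta^{d-1}C_1\le1/2$. Then (i) follows from \eqref{eq:gbound}. Next choose
\begin{equation*}
K=8\eta^{1-d},\qquad c_1=\min\Big\{1,\frac{\eta^{d-1}}{8C_2}\Big\},\qquad\Lambda_0=\max\{16\eta^{1-d},2/c_1\}.
\end{equation*}
By \eqref{eq:rbound}, $\Phi_q\ge2I$ whenever $\omega\in v$ and $S_v\ge KI$.

To prove (ii), fix a unit vector $p$. Let $\varphi(\eps)$ be the value of $p\cdot\Phi_qp$ when $S_v$ is replaced by $S_v+\eps I$. The map $\Phi_q$ is a composition of monotone concave maps, so it is monotone and concave. Since $\varphi(0)\le1$ and $\varphi(K)\ge2$, concavity gives $\varphi(\eps)-\varphi(0)\ge\eps/K$ for $0\le\eps\le K$. Monotonicity completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:opt}}

Let $K$, $c_1$, $\Lambda_0$ and $L$ be as in Lemma \ref{lem:tree}. Set
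\begin{equation*}
C_d=\frac{8(d+1)\log_2K}{c_1},\qquad\sigma=\frac{C_d}\Lambda.
\end{equation*}
For an adapted cube $\Omega$ with $\PP(\Omega)>0$ and an integer $M\ge1$, let $\mathcal U(\Omega,M)$ be the set of $W\in\mathcal W$ such that
\begin{equation*}
\PP\Big\{\lambda\in\Omega:\ \sup_{R\ge1}R^\sigma\cD_\lambda(R;A_W)>M\Big\}>\frac16\PP(\Omega).
\end{equation*}
If $W_j\to W$, then \eqref{eq:stability} and dominated convergence give $\cD_\lambda(R;A_{W_j})\to\cD_\lambda(R;A_W)$ for every $\lambda$ and $R$. By Fatou's lemma, $\mathcal U(\Omega,M)$ is open.

We prove in Steps 1--3 that it is dense. Fix $W_0\in\mathcal W$ and $0<\rho<1$, and put
\begin{equation*}
E=\{Y:\ y_1\in[0,\rho)\}\cup\{Y:\ y_2\in[0,\rho)\},\qquad|E|\le2\rho.
\end{equation*}
We will find $W\in\mathcal U(\Omega,M)$ that agrees with $W_0$ outside $E$. Below, $J$ is a large integer. The constants $c,C>0$ may depend on $d,\Lambda,\Omega,\rho$, but not on $J$ or on $\lambda\in\Omega$.

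\medskip\noindent\emph{Step 1: a deep tree.}
Fix a cube $q_0\supset\omega(\Omega)$, and call its dyadic subcubes of generation $JL$ \emph{leaves}. Given an input $S_q$ for each leaf $q$, we apply the maps of Lemma \ref{lem:tree} successively to the cubes of generations $(J-1)L,\dots,L,0$. At each stage, the outputs of the previous stage serve as inputs. Call the final output $F$.

We use only two inputs. The first, $S^0$, is the insulator. The second, $S^1$, is a laminate with a fraction $\delta\le\Lambda^{-2}$ of conductor and $1-\delta$ of insulator. The harmonic and arithmetic mean bounds give
\begin{equation*}
(1+\delta/2)S^0\le S^1\le(1+\Lambda^2\delta)S^0\le I
\end{equation*}
in the variables of Section \ref{sec:trees}. With such inputs $F$ is a composite, and by Lemma \ref{lem:tree}(i) all intermediate outputs are at most $I$.

Suppose that the input at the leaf containing $\omega$ is changed from $S^0$ to $S^1$. The resulting increment $\Delta F$ of $F$ satisfies
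\begin{equation}\label{eq:increment}
c\,\delta K^{-J}I\le\Delta F\le C\delta I.
\end{equation}
The lower bound follows by applying Lemma \ref{lem:tree}(ii) $J$ times. For the upper bound, monotonicity and homogeneity show that $F$ increases by a factor of at most $1+\Lambda^2\delta$. Since $M_\lambda$ and its inverse are bounded, \eqref{eq:increment} also holds in the original variables.

\medskip\noindent\emph{Step 2: resonant modulations.}
Let $H=\lfloor2^{JL/(d+1)}\rfloor$. For each leaf $q$, Dirichlet's theorem gives an integer $1\le a_0\le H^d$ and $a\in\Z^d$ with $|a_0c_q-a|_\infty\le1/H$. Put
\begin{equation*}
n_q=a_0m_0-\sum_{i=1}^da_im_i\ne0.
\end{equation*}
If $\omega\in q$, then $|a_0\omega-a|\le C(H^{-1}+H^d2^{-JL})\le C/H$. Therefore
\begin{equation}\label{eq:R}
|\lambda^Tn_q|\le\frac1R\quad\text{whenever }\omega\in q,\qquad\text{where }R:=c\,2^{JL/(d+1)}.
\end{equation}

Let $\psi_{q,j}(Y)=\cos(2\pi n_q\cdot Y+j\pi/2)$ for $j=1,\dots,4$. A \emph{state} $\beta$ assigns to each leaf a number $\beta_q\in\{0,1,2,3,4\}$. At a point $Y\in E$, we give the leaf $q$ the input $S^1$ if $\beta_q\ne0$ and $\psi_{q,\beta_q}(Y)>0$, and the input $S^0$ otherwise. Let $B^\beta(Y)$ be the resulting output $F$ for $Y\in E$, and let $B^\beta=A_{W_0}$ outside $E$. Then $B^\beta$ is a layout.

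Fix $\lambda\in\Omega$, let $q$ be the leaf containing $\omega$, and fix the states of all other leaves. Let $B$ be the coefficient with $\beta_q=0$. Let $G$ be its solution with slope $p=\lambda^Tn_q/|\lambda^Tn_q|$. We claim that
\begin{equation}\label{eq:fieldE}
\int_E|G|^2\ge c.
\end{equation}
Indeed, in the variables of Section \ref{sec:trees}, the fields $\one_{[0,\rho)}(y_2)e_1$ and $\one_{[0,\rho)}(y_1)e_k$, $k\ge2$, lie in $\ker\Gamma_\lambda$. So each component of $G$ has the same mean over one of the two slabs as over $\T^N$. The claim follows from the Cauchy-Schwarz inequality.

The positive parts of $\psi_{q,1},\dots,\psi_{q,4}$ add up to at least $1$. By \eqref{eq:fieldE}, there is $j$ such that $\psi=\psi_{q,j}$ satisfies $\int_E\psi_+|G|^2\ge c$. Let $B'$ be the coefficient with $\beta_q=j$, and let $G'$ be its solution with the same slope. The difference $B'-B$ vanishes outside $E\cap\{\psi>0\}$ and satisfies \eqref{eq:increment} on that set. By \eqref{eq:stability}, $\|G'-G\|\le C\delta$. Hence
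\begin{equation*}
\int\psi\,G\cdot(B'-B)G'\ge\int\psi\,G\cdot(B'-B)G-C\delta^2\ge c\,\delta K^{-J}-C\delta^2.
\end{equation*}
Take $\delta=c'K^{-J}$ with $c'$ small. By \eqref{eq:R} and Lemma \ref{lem:divcurl},
\begin{equation*}
\max\{\cD_\lambda(R;B),\cD_\lambda(R;B')\}\ge cK^{-2J}\ge cR^{-\sigma/2}.
\end{equation*}
In the last inequality we used $L\ge c_1\Lambda/2$, which gives $2(d+1)L^{-1}\log_2K\le\sigma/2$.

\medskip\noindent\emph{Step 3: one window for many frequencies.}
Fix $J$ so large that $R\ge1$ and $cR^{\sigma/2}>M$. By Step 2, for each $\lambda\in\Omega$, at least one fifth of all states $\beta$ satisfy $R^\sigma\cD_\lambda(R;B^\beta_\lambda)>M$. Averaging over $\lambda$, we find a single state such that the layout $B=B^\beta$ satisfies
\begin{equation}\label{eq:bad}
\PP\big\{\lambda\in\Omega:\ R^\sigma\cD_\lambda(R;B_\lambda)>M\big\}>\frac16\PP(\Omega).
\end{equation}
By Lemma \ref{lem:subst} and Fatou's lemma, \eqref{eq:bad} also holds for a layout of lower rank that equals $A_{W_0}$ outside $E$. After finitely many such steps we reach a layout $A_W$ of rank $0$. Then $W\in\mathcal U(\Omega,M)$ and $|W\triangle W_0|\le2\rho$. This proves density.

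\medskip\noindent\emph{Step 4: conclusion.}
There are countably many pairs $(\Omega,M)$. By Baire's theorem, the intersection of the sets $\mathcal U(\Omega,M)$ is a dense $G_\delta$. Let $W$ belong to it, and put
\begin{equation*}
\mathcal S_M=\Big\{\lambda:\ \sup_{R\ge1}R^\sigma\cD_\lambda(R;A_W)>M\Big\}.
\end{equation*}
For $\PP$-almost every $\lambda$, all small dyadic cubes $\Omega\ni\lambda$ are adapted and have positive measure. For these cubes, $\PP(\mathcal S_M\cap\Omega)/\PP(\Omega)>1/6$. By the martingale convergence theorem, this ratio tends to $\one_{\mathcal S_M}(\lambda)$ almost everywhere as $\Omega$ shrinks to $\lambda$. Hence $\PP(\mathcal S_M)=1$ for every $M$.

Since $\cD_\lambda$ is bounded by \eqref{eq:energy}, we conclude that $\limsup_{R\to\infty}R^\sigma\cD_\lambda(R;A_W)=\infty$ for $\PP$-almost every $\lambda$. By Lemma \ref{lem:parseval}, this proves Theorem \ref{thm:opt}. \qed

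\end{document}
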